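\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\tn}{\widetilde\nabla}
\newcommand{\bq}{\begin{equation}}
\newcommand{\eq}{\end{equation}}

\title[Global weak solutions to the Landau and nonlinear Fokker--Planck equations]
{Global existence of weak solutions to the Landau and nonlinear
Vlasov--Fokker--Planck equations in a periodic slab}
\author{Claude}
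\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We consider the Landau equation with Maxwellian molecules or moderately soft
potentials, and the nonlinear Fokker--Planck equation with collision frequency
$\rho^\alpha$, $0\le\alpha\le1$, in one periodic space variable. For every initial
datum of finite mass, energy, and entropy, we construct a global solution in the
sense of distributions, with no renormalization and no defect measure. The solution
conserves mass, momentum, and energy, and obeys the $H$-theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Landau and nonlinear Vlasov--Fokker--Planck equations}
The Landau equation describes a gas or plasma in which grazing collisions dominate,
and the nonlinear Vlasov--Fokker--Planck (VFP) equation is a simpler model with the
same conservation laws and equilibria. In both, the physical collision frequency is
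proportional to the local density. The collision term is then quadratic in the
density, while mass, energy, and entropy only place the density in $L\log L$. The
purpose of this paper is to solve these equations globally, for large data and in
the ordinary sense of distributions, when the unknown depends on one space variable.

Let $f=f(x,v,t)\ge0$ with $x\in\T=\R/\mathbb Z$, $v\in\R^N$, and $t\ge0$. We study
\bq\label{main}
\pa_tf+v_1\pa_xf=Q(f),\qquad f(x,v,0)=f_0(x,v).
\eq
Here $Q$ is either the Landau operator
\bq\label{QL}
Q_{\rm L}(f):=\nabla_v\cdot\int_{\R^N}|z|^{\gamma+2}\,\Pi\,
(f_*\nabla f-f\nabla f_*)\,dv_*,\qquad N\ge2,\quad -2<\gamma\le0,
\eq
where $z=v-v_*$, $\Pi=I-z\otimes z/|z|^2$, and a star denotes evaluation at $v_*$,
or the VFP operator
\bq\label{QF}
Q_{\rm FP}(f):=\rho^\alpha\,\nabla_v\cdot\big(T\nabla_vf+(v-u)f\big),
\qquad N\ge1,\quad 0\le\alpha\le1 .
\eq
The density, mean velocity, and temperature are
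\[
\rho=\int f\,dv,\qquad \rho u=\int vf\,dv,\qquad N\rho T=\int|v-u|^2f\,dv,
\]
with $u=0$ and $T=0$ where $\rho=0$. The family \eqref{QF} is equation (20) of
\cite{Vi02}, and $\alpha=1$ gives Dougherty's operator \cite{Dou64} with collision
frequency $\rho$.

Let us review what is known. For the inhomogeneous Landau equation, regular
solutions exist near a Maxwellian \cite{Guo02}, near vacuum \cite{Luk19}, and for
short times \cite{HST19}. In the homogeneous case there are global weak solutions
\cite{Vi98} and global smooth solutions \cite{GS25}. For large inhomogeneous data,
Lions \cite{Li94} proved strong compactness, and Villani \cite{Vi96} constructed
renormalized solutions with a defect measure, see also \cite{AV04}. In that theory
one obtains an inequality for concave functions of $f$, and the collision term
itself is not known to be a distribution. For the VFP equation, weak solutions with
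large data were constructed for $\alpha=0$ by Carlen and Gangbo \cite{CG04} and by
Choi, Hwang, and Yoo \cite{CHY}. Choi and Song \cite{CS} treated bounded collision
frequencies and data of finite mass, energy, and entropy. They point out that for
the frequency $\rho$ even the meaning of the weak formulation is in question.
Solutions near equilibrium and near homogeneous states are studied in \cite{LY21}
and \cite{So26}. Unbounded frequencies are allowed in \cite{AZ,IM21}, but there $u$
and $T$ are frozen, so that a maximum principle bounds the density.

The work closest to ours concerns the Boltzmann equation in a slab. Cercignani
\cite{Ce92,Ce95,Ce05} used the interaction functional of Bony \cite{Bo87} to obtain
energy-conserving weak solutions, for truncated kernels and later for Maxwellian
molecules. For cutoff kernels that approach can start from the DiPerna--Lions
solutions, which have no defect measure. No such starting point is available for
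\eqref{QL} or \eqref{QF}, and an $L^1$ bound on the collision term does not prevent
it from concentrating along an approximating sequence. As far as we know, global
distributional solutions with large inhomogeneous data have not been obtained for
the Landau equation, or for \eqref{QF} with any $\alpha>0$, even in one space
dimension. We obtain them here.

\subsection{Conservation laws and entropy inequality}
Write
\[
F:=ff_*,\qquad \tn:=\nabla_v-\nabla_{v_*},\qquad \xi:=\tn\log F .
\]
The weak forms of the two operators are
\begin{align}
\la Q_{\rm L}(f),\vp\ra&:=\iint F|z|^\gamma k_\vp\,dvdv_*,\label{wL}\\
\la Q_{\rm FP}(f),\vp\ra&:=\rho^\alpha\int f\big(T\Delta\vp-(v-u)\cdot\nabla\vp\big)dv,
\label{wF}
\end{align}
where
\bq\label{kphi}
k_\vp:=\tfrac12|z|^2\,\Pi:(\nabla^2\vp+\nabla^2\vp_*)-(N-1)z\cdot(\nabla\vp-\nabla\vp_*)
=\tfrac12\tn\cdot\big(|z|^2\Pi(\nabla\vp-\nabla\vp_*)\big).
\eq
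Note that $|k_\vp|\le C\|\nabla^2\vp\|_{L^\infty}|z|^2$. If $\nabla^2\vp$ is
bounded, the integrals \eqref{wL} and \eqref{wF} thus converge at each $(x,t)$ where
$f$ has finite mass and energy. They vanish for $\vp=1,v,|v|^2$, which formally
gives the conservation laws. The entropy dissipation $D(f)=-\int Q(f)\log f\,dv\ge0$
equals
\[
D_{\rm L}(f)=\frac12\iint|z|^{\gamma+2}F|\Pi\xi|^2\,dvdv_*,\qquad
D_{\rm FP}(f)=\rho^\alpha\Big(4T\int|\nabla_v\sqrt f|^2dv-N\rho\Big).
\]
For rough $f$, we understand $D_{\rm L}$ by duality, with $a=|z|^{\gamma+2}\Pi$:
\bq\label{dual}
D_{\rm L}(f)=\sup_{Y\in C_c^1(\{v\ne v_*\};\R^N)}
\Big\{-\iint F\big(\tn\cdot(aY)+\tfrac12aY\cdot Y\big)dvdv_*\Big\}.
\eq

\subsection{Notations and main result}
We set $\jv=(1+|v|^2)^{1/2}$, $E=E_f=\int\jv^2f\,dv$, and
$\log_\pm s=\max\{\pm\log s,0\}$. When the variables are not displayed, $\int$
and $\iint$ refer to $dv$ and $dvdv_*$, and $\nabla=\nabla_v$. We write
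$\chi_R(v)=\chi_1(v/R)$, where $0\le\chi_1\in C_c^\infty(\R^N)$ equals $1$ on the
unit ball.

\begin{definition}\label{def}
A function $f\ge0$ is a global weak solution to \eqref{main} if
\begin{enumerate}[(i)]
\item $f$ is weakly continuous from $[0,\infty)$ to $L^1(\T\times\R^N)$, and
$(\jv^2+|\log f|)f\in L^\infty(0,\infty;L^1(\T\times\R^N))$;
\item for every $\phi\in C_c^2(\T\times\R^N\times[0,\infty))$, the function
$(x,t)\mapsto\la Q(f),\phi\ra$ is integrable, and
\[
\iint f_0\phi|_{t=0}\,dvdx+\int_0^\infty\!\!\iint f(\pa_t\phi+v_1\pa_x\phi)\,dvdxdt
+\int_0^\infty\!\!\int_\T\la Q(f),\phi\ra\,dxdt=0.
\]
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm}
Let $Q$ be given by \eqref{QL} or \eqref{QF}, and let $f_0\ge0$ satisfy
\[
\iint_{\T\times\R^N}(\jv^2+|\log f_0|)f_0\,dvdx<\infty .
\]
Then \eqref{main} has a global weak solution $f$ with the following properties.
\begin{enumerate}[(i)]
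\item There is $M_\infty\in L^1_{loc}(\T\times[0,\infty))$ such that, a.e.,
$|\la Q(f),\vp\ra|\le M_\infty\|\nabla^2\vp\|_{L^\infty}$ for all
$\vp\in C^2(\R^N)$ with bounded Hessian.
\item The local conservation laws of mass and momentum hold in the sense of
distributions.
\end{enumerate}
Furthermore, for all $t\ge0$,
\bq\label{cons}
\iint(1,v,|v|^2)f(t)\,dvdx=\iint(1,v,|v|^2)f_0\,dvdx
\eq
and
\bq\label{H}
\iint f(t)\log f(t)\,dvdx+\int_0^t\!\!\int_\T D(f)\,dxds\le\iint f_0\log f_0\,dvdx .
\eq
\end{theorem}

\begin{remark}
For $N=3$, we obtain solutions of the full equation on $\T^3\times\R^3$ for all
such data which are independent of $x_2$ and $x_3$. No symmetry in $v$ is needed,
and vacuum is allowed.
\end{remark}

\begin{remark}
The restriction to one space variable is essential to our proof. The theorem covers
neither hard potentials nor $\gamma\le-2$, and in particular not the Coulomb case.
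We make no claim about uniqueness or local conservation of energy. We bypass the
renormalized formulation of \cite{Vi96}, and do not decide whether it holds with
equality.
\end{remark}

\subsection{Strategy of the proof}
We follow the plan of Choi, Hwang, and Yoo \cite{CHY}. Since the coefficients are
velocity integrals of $f$, one regularizes in a way compatible with the
conservation laws and the entropy, propagates a moment beyond the energy, and
identifies the nonlinear terms almost everywhere by velocity averaging. In
\cite{CHY} this rests on bounds for $\|f\|_{L^\infty}$ and for the third moment,
whose proofs need a bounded collision frequency. We replace them in three steps.

First, we do not truncate the collision frequency, because we need the full entropy
dissipation at high density. We add instead the absorption term $-\delta E_f^2f$. It
yields a maximum principle for fixed $\delta$, and the entropy bound makes it vanish
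as $\delta\to0$.

Next, Bony's functional for mass and momentum controls $\iint Fz_1^2$ in
$L^1_{x,t}$. The remaining components of $z$ are recovered from the entropy
dissipation and the balance of $v_1^2$, in the spirit of \cite{Ce95,Ce05}. Near
$z=0$ we estimate the weak form by the dissipation, as in \cite{Vi98}. This bounds
the collision term in $L^1$ and propagates a slightly superquadratic moment.

The last step, which is the main new point, excludes concentration. We apply Bony's
functional to the \emph{entropy} balance and the balance of $\arctan v_1$. The
result is a term which gains a logarithm of the density, plus an error due to the
nonconvective part of the entropy flux. We bound this error by the dissipation and
the quantities already controlled, with constants independent of the local mass,
energy, and entropy. The collision terms are therefore equi-integrable, and Vitali's
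theorem applies.

\subsection{Organization of the paper}
Section \ref{sec:reg} introduces and solves the regularized equation. The estimates
independent of $\delta$ are derived in Section \ref{sec:unif}, and Theorem \ref{thm}
is proved in Section \ref{sec:main}. Appendix \ref{app} contains the proof of a
functional inequality for the Landau dissipation.

\section{A regularized equation}\label{sec:reg}

Let $\delta\in(0,1)$ and $q=N+6$. We define $Q_\delta$ by replacing $|z|^\gamma$ in
\eqref{QL} and \eqref{wL}, or $\rho^\alpha$ in \eqref{QF} and \eqref{wF}, with
\[
\varpi:=(\delta^2+|z|^2)^{\gamma/2}\qquad\mbox{or}\qquad
\nu:=\rho(\delta+\rho)^{\alpha-1},
\]
respectively. The same replacement defines the dissipation $D_\delta$. Observe that
\bq\label{varpi}
\la z\ra^\gamma\le\varpi\le|z|^\gamma,\qquad \nu\le\rho^\alpha\le1+\rho,
\qquad \nu=\rho\ \mbox{ if }\alpha=1 .
\eq
The regularized problem is
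\bq\label{reg}
\pa_tf+v_1\pa_xf=Q_\delta(f)+\delta\nabla\cdot(\jv^2\nabla f)-\delta E_f^2f
\eq
with the initial datum
\[
f_{0,\delta}:=\min\{f_0,\delta^{-1}\jv^{-q}\}+\delta\jv^{-q}.
\]
Since $f_{0,\delta}\le f_0+\jv^{-q}$, dominated convergence gives
$\jv^2f_{0,\delta}\to\jv^2f_0$ and $f_{0,\delta}\log f_{0,\delta}\to f_0\log f_0$
in $L^1$.

\begin{proposition}\label{prop:reg}
The equation \eqref{reg} has a weak solution $f=f_\delta$ on the time interval
$[0,1/\delta]$ such that
\bq\label{qual}
C_\delta^{-1}\jv^{-q}\le f\le C_\delta\jv^{-q},\qquad
\jv^2|\nabla f|^2/f\in L^1_{x,v,t}.
\eq
For $\vp\in C^2(\R^N)$ with $|\nabla^2\vp|\le C\jv^{1/2}$, it satisfies
\bq\label{bal}
\pa_t\int f\vp+\pa_x\int v_1f\vp
=\la Q_\delta(f),\vp\ra+\delta\int f\,\nabla\cdot(\jv^2\nabla\vp)-\delta E^2\int f\vp,
\eq
and moreover
\bq\label{ent}
\pa_t\int f\log f+\pa_x\int v_1f\log f
=-D_\delta(f)-\delta\int\jv^2\frac{|\nabla f|^2}f-\delta E^2\int f(1+\log f).
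\eq
Both identities hold in the sense of distributions, with the initial values given
by $f_{0,\delta}$.
\end{proposition}

\subsection{A regularized and linearized equation}
For $g\ge0$, let
\[
\mathcal L_gf:=\nabla\cdot(A_g\nabla f+b_gf)-\delta E_g^2f,
\]
where
\begin{align*}
A_g&=\delta\jv^2I+(\varpi|z|^2\Pi)*_vg,&b_g&=(N-1)(\varpi z)*_vg&&\mbox{(Landau)},\\
A_g&=\delta\jv^2I+\nu_gT_gI,&b_g&=\nu_g(v-u_g)&&\mbox{(VFP)}.
\end{align*}
The right-hand side of \eqref{reg} is $\mathcal L_ff$. In both cases,
\bq\label{coef}
A_g\ge\delta\jv^2I,\qquad
\frac{|A_g|}{\jv^2}+\frac{|\nabla\cdot A_g|+|b_g|}{\jv}+|\nabla\cdot b_g|
\le C_\delta(1+E_g).
\eq
Let $X$ be the space of functions $f$ with $f$ and $\jv\nabla f$ in
$L^2(\T\times\R^N\times(0,1/\delta))$.

\begin{lemma}\label{lem:lin}
Suppose that $E_g$ is bounded. Then $\pa_tf+v_1\pa_xf=\mathcal L_gf$ has a unique
solution $f\in X$ with datum $f_{0,\delta}$. It satisfies
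\bq\label{barrier}
\|f\|_X\le C,\qquad C^{-1}\jv^{-q}\le f\le2\delta^{-1}e^{\Lambda t}\jv^{-q},
\eq
where $C$ depends on $\delta$ and $\|E_g\|_{L^\infty}$, while $\Lambda$ is
independent of $g$. For $\beta\in C^2(0,\infty)$,
\bq\label{chain}
(\pa_t+v_1\pa_x)\beta(f)=\nabla\cdot\big(A_g\nabla\beta(f)+b_g\beta(f)\big)
+(f\beta'(f)-\beta(f))\nabla\cdot b_g-\delta E_g^2f\beta'(f)
-\beta''(f)A_g\nabla f\cdot\nabla f.
\eq
\end{lemma}

\begin{proof}
We use the variational method of \cite[Appendix A]{De86}. The transport operator is
skew-symmetric on test functions. By \eqref{coef}, the form associated with
$C-\mathcal L_g$ is bounded and coercive on $X$ for large $C$. Hence J.-L. Lions'
representation theorem gives a solution with $\|f\|_X\le C$.

If $h\in X$ solves the equation with an $L^2$ source, then $\chi_Rh\in L^2_{x,t}H^1_v$
and $(\pa_t+v_1\pa_x)(\chi_Rh)\in L^2_{x,t}H^{-1}_v$. Smooth functions are dense in
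this class, so the chain rule holds locally in $v$, up to the initial time. We apply
it to $h_+^2$ with the weight $\chi_R^2$. Since $\jv|\nabla\chi_R|\le C$, the
cutoff errors are bounded by the integral of $C(h^2+\jv^2|\nabla h|^2)$ over
$\{|v|\ge R\}$, and vanish as $R\to\infty$. Gr\"onwall's lemma then shows that
$h\le0$ if the datum and the source are nonpositive. This gives uniqueness and the
comparison principle.

Finally, \eqref{coef} yields
\[
-C_\delta(1+E_g)-\delta E_g^2\le\jv^q\mathcal L_g\jv^{-q}
\le C_\delta(1+E_g)-\delta E_g^2\le\Lambda .
\]
The pointwise bounds in \eqref{barrier} follow by comparison, and they justify
\eqref{chain}.
\end{proof}

We also need velocity averaging with an $L^1$ right-hand side. The statement is
classical, see \cite{LPT94}. In one space dimension it has a short proof by
Tartar's method.

\begin{lemma}\label{lem:avg}
Let $g_n$ be bounded in $L^\infty(\T\times\R^N\times(0,t_*))$, and suppose that
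$(\pa_t+v_1\pa_x)g_n=\sum_{|l|\le2}\pa_v^lG_{n,l}$, where $G_{n,l}$ is bounded in
$L^1(\{|v|\le R\})$ for each $R$. Then, for $\vp\in C_c^\infty(\R^N)$, the sequence
$\int g_n\vp$ is relatively compact in $L^1(\T\times(0,t_*))$.
\end{lemma}

\begin{proof}
Extract a subsequence such that $w_n:=g_n-g\to0$ weakly-$\star$. The field
$(\int w_n\vp,\int v_1w_n\vp)$ is bounded in $L^\infty$, and its divergence in
$(t,x)$ is bounded in measures. By Murat's lemma, this divergence is relatively
compact in $H^{-1}_{loc}$. The div--curl lemma \cite{Ta79} then gives
\[
\iint w_n(v)w_n(v_*)\,z_1K(v,v_*)\to0\quad\mbox{in }\mathcal D'(\T\times(0,t_*))
\]
for every tensor product $K$ of test functions. By density in $L^1$, the same holds
for bounded $K$ of compact support. We take
$K=\vp\vp_*\mathbf 1_{|z_1|>\e}/z_1$ and let $\e\to0$. Thus the bounded sequence
$(\int w_n\vp)^2$ tends to zero in $\mathcal D'$, and hence in $L^1$.
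\end{proof}

\subsection{Weak solutions to the regularized equation}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
By Lemma \ref{lem:lin}, the map $g\mapsto f$ sends the closed convex set
\[
\mathcal K:=\{g\in L^2:0\le g\le2\delta^{-1}e^{\Lambda t}\jv^{-q}\}
\]
into itself, and its image is bounded in $X$. By Lemma \ref{lem:avg}, any fixed
mollification in $v$ of the image is locally relatively compact. The bound on
$\nabla f$ and the uniform decay then make the image relatively compact in $L^2$.

If $g_n\to g$ in $\mathcal K$, then $\int\jv^2|g_n-g|\to0$ a.e. along a subsequence.
The coefficients therefore converge a.e. and locally boundedly, and uniqueness for
the linear problem shows that the map is continuous. Schauder's theorem gives a
fixed point $f$.

We now use \eqref{chain} with $\beta(s)=s\log s$ and the weight $\chi_R^2$. With
integration over all variables, this gives
\[
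\delta\iiint\chi_R^2\jv^2\frac{|\nabla f|^2}f
\le C_\delta+C_\delta\iiint\chi_R\jv|\nabla f|(1+|\log f|).
\]
As $f(1+\log^2f)$ is integrable, Young's inequality proves \eqref{qual}. The bounds
\eqref{qual} allow us to remove the cutoff $\chi_R$ from the weak forms of
\eqref{reg} and \eqref{chain}, which yields \eqref{bal} and \eqref{ent}.
\end{proof}

\section{Uniform bound estimates}\label{sec:unif}

We assume $f_0\not\equiv0$, since otherwise $f=0$ is a solution. Fix $t_*>0$, set
$\Omega=\T\times(0,t_*)$, and write $\|\cdot\|_1$ for the norm of $L^1(\Omega)$. In
this section $f=f_\delta$, $D=D_\delta(f_\delta)$, and $\delta$ is small depending
on $t_*$ and $f_0$. All constants are independent of $\delta$. Pointwise
inequalities are meant for a.e. $(x,t)$, and \eqref{qual} justifies the integrations
by parts in the velocities. Our goal is the following result.

\begin{proposition}\label{prop:equi}
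For each $\phi\in C_c^2(\T\times\R^N\times[0,\infty))$, the family
$\la Q_\delta(f_\delta),\phi\ra$ is bounded and equi-integrable in $L^1(\Omega)$.
\end{proposition}

\subsection{Energy, entropy, and interaction estimates}

\begin{lemma}\label{lem:basic}
We have
\bq\label{basic}
\sup_{t\le t_*}\iint(\jv^2+|\log f|)f\,dvdx
+\Big\|D+\delta\int\jv^2\frac{|\nabla f|^2}f
+\delta E^2\int(\jv^2+|\log f|)f\Big\|_1\le C
\eq
and
\bq\label{absorb}
\lim_{\delta\to0}\Big\|\delta E^2\int f(1+\log_-f)\Big\|_1=0 .
\eq
\end{lemma}

\begin{proof}
Taking $\vp=\jv^2$ in \eqref{bal}, we bound $\sup_t\int_\T E\,dx$ and
$\|\delta E^3\|_1$. In particular, $\|\delta E^2\|_1\le C\delta^{1/3}$. The
elementary inequality
\bq\label{carl}
s\log_-s\le sy+e^{-y}\qquad(s,y\ge0)
\eq
gives $\int f\log_-f\le\e E+C_\e$ for every $\e>0$. Hence
$\|\delta E^2\int f\log_-f\|_1\to0$, and \eqref{basic} follows by integrating
\eqref{ent}. For $K>1$, we also have
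\[
f\le K\mathbf 1_{|v|\le K}+\frac{f\log_+f}{\log K}+\frac{|v|^2f}{K^2}.
\]
Thus $\|\delta E^2\rho\|_1\le C_K\delta^{1/3}+C/\log K$, which proves
\eqref{absorb}.
\end{proof}

We record three consequences. The total mass stays above a positive constant on
$[0,t_*]$. The right-hand side of \eqref{ent} is bounded in $L^1(\Omega)$. So are
the last two terms in \eqref{bal} whenever $\nabla^2\vp$ is bounded.

The next lemma is the periodic form of Bony's estimate \cite{Bo87,Ce92}. A bar
denotes the integral over $\T$.

\begin{lemma}\label{lem:bony}
For $i=1,2$, let $a_i,b_i\in L^\infty(\Omega)$ and $s_i\in L^1(\Omega)$ satisfy
$\pa_ta_i+\pa_xb_i=s_i$. Then
\[
\Big|\int_\Omega(a_1b_2-a_2b_1)\,dxdt-\int_0^{t_*}(\bar a_1\bar b_2-\bar a_2\bar b_1)\,dt\Big|
\le\prod_{i=1}^2\big(\|a_i\|_{L^\infty_tL^1_x}+\|s_i\|_1\big).
\]
\end{lemma}

\begin{proof}
By mollification we may assume smoothness in $x$. Let $k$ be the periodic function
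with $k(x)=\frac12-x$ on $(0,1)$, whose derivative is the Dirac mass minus $1$. The
function $P(t)=\iint k(x-y)a_1(x)a_2(y)\,dxdy$ satisfies
\[
P'=-\int_\T(a_1b_2-a_2b_1)\,dx+\bar a_1\bar b_2-\bar a_2\bar b_1
+\iint k(x-y)\big(s_1(x)a_2(y)+a_1(x)s_2(y)\big)dxdy .
\]
We integrate in time and use $|k|\le\frac12$.
\end{proof}

Applying the lemma to \eqref{bal} with $\vp=1$ and $\vp=v_1$, we obtain
\bq\label{B}
\|B\|_1\le C,\qquad B:=\frac12\iint Fz_1^2=\rho\int(v_1-u_1)^2f .
\eq

\subsection{Integrability of the collision term}
We define
\[
G:=\iint F|z|^2\la z\ra^\gamma\quad\mbox{(Landau)},\qquad
G:=\nu\rho T\quad\mbox{(VFP)},\qquad M:=E+B+D+G .
\]

\begin{lemma}\label{lem:M}
We have $\|M\|_1\le C$ and
$|\la Q_\delta(f),\vp\ra|\le C_N\|\nabla^2\vp\|_{L^\infty}M$.
\end{lemma}

\begin{proof}
$\bullet$ (Landau) Let $\theta$ be a bounded function of $|z|$ and $v+v_*$ which
vanishes for large $|z|$. The vector field in \eqref{kphi} is tangent to the spheres
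on which $|z|$ and $v+v_*$ are constant. Integration by parts therefore produces no
derivative of $\theta$, and
\[
\iint\theta Fk_\vp=-\frac12\iint\theta F|z|^2\,\Pi\xi\cdot(\nabla\vp-\nabla\vp_*).
\]
By the Cauchy--Schwarz inequality,
\bq\label{CS}
\Big|\iint\theta Fk_\vp\Big|^2\le
D\iint\theta^2\varpi^{-1}F|z|^2|\Pi(\nabla\vp-\nabla\vp_*)|^2 .
\eq
For $\vp=v_1^2$, we have $k_\vp=2(|z|^2-Nz_1^2)$ and $|\nabla\vp-\nabla\vp_*|=2|z_1|$.
Hence, for any set $S\subset\{|z|\le2L\}$ defined in terms of $|z|$ and $v+v_*$,
\bq\label{iso}
\iint_SF|z|^2\le N\iint_SFz_1^2+C_L\Big(D\iint_SFz_1^2\Big)^{1/2}.
\eq
In particular, $\iint_{|z|\le1}F|z|^2\le C(B+D)$. Next take
$\theta=\varpi\mathbf 1_{|z|\le r}$ in \eqref{CS}, with $r\le1$.If $|\Pi(\nabla\vp-\nabla\vp_*)|\le c_\vp|z|$ for $|z|\le1$, then \eqref{varpi} gives
\bq\label{near}
\Big|\iint_{|z|\le r}F\varpi k_\vp\Big|\le Cc_\vp\,r^{1+\gamma/2}(B+D).
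\eq
By \eqref{bal} and \eqref{basic}, the integral of $\la Q_\delta(f),v_1^2\ra$ over
$\Omega$ is bounded. Since $\varpi\le1$ for $|z|>1$, we also have
\[
2\iint_{|z|>1}F\varpi|z|^2\le\la Q_\delta(f),v_1^2\ra+C(B+D).
\]
Thus $\|G\|_1\le C$. The pointwise assertion follows from \eqref{near} with $r=1$,
because $\varpi\le2\la z\ra^\gamma$ for $|z|>1$.

\noindent$\bullet$ (VFP) Here
$\la Q_\delta(f),v_1^2\ra=2G-2\nu\int(v_1-u_1)^2f\ge2G-2(E+B)$, so that
$\|G\|_1\le C$ in the same way. Replacing $\nabla\vp(v)$ by
$\nabla\vp(v)-\nabla\vp(u)$ in \eqref{wF}, we get
\bq\label{FPG}
|\la Q_\delta(f),\vp\ra|\le C_N\|\nabla^2\vp\|_{L^\infty}G .
\eq
This completes the proof.
\end{proof}

\subsection{A velocity moment beyond the energy}
We choose $\Phi\in C^2([0,\infty))$ such that
\[
\Phi(0)=\Phi'(0)=0,\qquad0\le\Phi''(s)\le\frac1{1+s},\qquad
\lim_{s\to\infty}\Phi'(s)=\infty,\qquad\iint\Phi(|v|^2)f_0\,dvdx<\infty .
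\]
To do so, take $s_j\ge1$ with $s_{j+1}>2s_j$ and
$\iint_{|v|^2>s_j}|v|^2f_0\,dvdx\le2^{-j}$, and let $\Phi''$ be a sum of bumps
supported in the intervals $[s_j,2s_j]$, each of integral $1/10$.

For $R,L>0$, we set $W:=|u|^2+NT=\rho^{-1}\int|v|^2f$ and
\[
Z_{R,L}:=\iint_{|v|\le R,\ |v_*|\ge L}F\varpi|z|^2\quad\mbox{(Landau)},\qquad
Z_{R,L}:=\mathbf 1_{W\ge L^2}\,\nu\int_{|v|\le R}(T+|v-u|)f\quad\mbox{(VFP)}.
\]

\begin{lemma}\label{lem:mom}
We have $\sup_{t\le t_*}\iint\Phi(|v|^2)f\,dvdx\le C$. Moreover, for each $R$,
\[
\lim_{L\to\infty}\sup_\delta\|Z_{R,L}\|_1=0 .
\]
\end{lemma}

\begin{proof}
Let $\vp=\Phi(|v|^2)$, and abbreviate $\Phi'=\Phi'(|v|^2)$. We shall find
$\mathcal P\ge0$ such that
\bq\label{povz}
\la Q_\delta(f),\vp\ra\le CM-\mathcal P .
\eq
Since $(1+s)\Phi'(s)\le\Phi(s)+s$, we have
$\nabla\cdot(\jv^2\nabla\vp)\le C(\jv^2+\vp)$. Thus \eqref{bal}, \eqref{povz}, and
Gr\"onwall's lemma will give the moment bound together with $\|\mathcal P\|_1\le C$.

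\noindent$\bullet$ (Landau) As $\Pi v=\Pi v_*$, we have
$\Pi(\nabla\vp-\nabla\vp_*)=2(\Phi'-\Phi'_*)\Pi v$. For $|z|\le1$, we have
$|\Phi'-\Phi'_*|\le C|z|/\jv$, so \eqref{near} applies. For $|z|>1$, we use
\begin{align*}
k_\vp&=2|z|^2|\Pi v|^2(\Phi''+\Phi''_*)-(N-1)(|v|^2-|v_*|^2)(\Phi'-\Phi'_*)\\
&\le4|z|^2-(N-1)(|v|^2-|v_*|^2)(\Phi'-\Phi'_*).
\end{align*}
This proves \eqref{povz} with
$\mathcal P=\iint_{|z|>1}F\varpi(|v|^2-|v_*|^2)(\Phi'-\Phi'_*)$. If $L\ge2R+2$, then
$(\Phi'(L^2)-\Phi'(R^2))Z_{R,L}\le3\mathcal P$, and the second assertion follows.

\noindent$\bullet$ (VFP) Let $c=v-u$ and $d=\Phi'(|v|^2)-\Phi'(W)$. Since
$\int(NT-v\cdot c)f=0$,
\[
\la Q_\delta(f),\vp\ra\le4G+2\nu\int d\,(NT-v\cdot c)f .
\]
If $|v|^2\ge W$, then $v\cdot c\ge0$ and $0\le d\le|v|^2/W$, so this region
contributes at most $CG$. If $|v|^2<W$, then $d\le0$ and
\[
|d||v|\le2|v|\log(\sqrt W/|v|)\le2(\sqrt W-|v|)\le2(|c|+\sqrt{NT}).
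\]
Hence $\nu\int_{|v|^2<W}|d\,v\cdot c|f\le CG$, and \eqref{povz} holds with
$\mathcal P=\nu T\int_{|v|^2<W}|d|f$. For large $L$, the part of $Z_{R,L}$
containing $T$ is at most $\mathcal P/(\Phi'(L^2)-\Phi'(R^2))$.

For the other part, let $L\ge4R$ and $W\ge L^2$. If $|u|\ge L/2$, then $|c|\ge L/4$
for $|v|\le R$. If $|u|<L/2$, then $NT\ge L^2/2$, and we use
$\int|c|f\le\rho\sqrt{NT}$. In both cases $\nu\int_{|v|\le R}|c|f\le CG/L$.
\end{proof}

\subsection{A logarithmic gain of integrability}
Let $\psi(v):=\arctan v_1$ and
\[
\widetilde\psi(v,t):=\psi(v)-\frac{\iint\psi f\,dvdx}{\iint f\,dvdx},
\qquad|\widetilde\psi|\le\pi .
\]
By \eqref{bal}, Lemma \ref{lem:M}, and the lower bound on the total mass, the
quotient has a time derivative bounded in $L^1(0,t_*)$. Consequently the pairs
\[
(a_1,b_1):=\int(1,v_1)f\log f,\qquad(a_2,b_2):=\int(1,v_1)\widetilde\psi f
\]
satisfy balance laws with sources bounded in $L^1(\Omega)$. We have no uniform bound
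on $\bar b_1$, but $\bar a_2=0$ by construction, and $\bar a_1\bar b_2$ is bounded.
Lemma \ref{lem:bony} therefore gives
\bq\label{pair}
\int_\Omega(a_1b_2-a_2b_1)\,dxdt\le C .
\eq
To extract a positive quantity from \eqref{pair} in the Landau case, we use the
following inequality. Its proof is given in Appendix \ref{app}.

\begin{lemma}\label{lem:ratio}
In the Landau case, $\ell:=\log(f/f_*)$ satisfies
\[
\iint F\min\{|z|^2,1\}\,\ell^2\le C_{N,\gamma}(D+G).
\]
\end{lemma}

\begin{lemma}\label{lem:gain}
The following estimates hold.
\begin{enumerate}[(i)]
\item In the Landau case, $\big\|\iint z_1(\psi-\psi_*)F\log_+F\big\|_1\le C$.
\item In the VFP case with $\alpha=1$, $\|\rho^2\kappa\log_+\rho\|_1\le C$, where
\[
\kappa:=\frac1\rho\int(v_1-u_1)\big(\psi(v)-\psi(u)\big)f\ge0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Symmetrizing in $(v,v_*)$, we find
\[
4(a_1b_2-a_2b_1)=-4\iint Fz_1\widetilde\psi_*\log f
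=\iint z_1(\psi-\psi_*)F\log_+F-{\rm I}-{\rm II},
\]
where
\[
{\rm I}:=\iint z_1(\psi-\psi_*)F\log_-F,\qquad
{\rm II}:=\iint Fz_1(\widetilde\psi+\widetilde\psi_*)\,\ell .
\]
By \eqref{pair}, it suffices to show that ${\rm I}+|{\rm II}|\le CM$.

\noindent$\bullet$ Estimate of I: We have
$0\le z_1(\psi-\psi_*)\le\pi|z_1|\min\{|z|,1\}$ and
$\log_-F\le\log_-f+\log_-f_*$. We use \eqref{carl} with $s=f$ and
$y=(N+2)\log\la z\ra$ to get
\[
{\rm I}\le C\rho+C\iint F|z_1|\min\{|z|,1\}\log\la z\ra\le C(\rho+B+G).
\]
The last step is Young's inequality, and it uses $\gamma>-2$.

\noindent$\bullet$ Estimate of II: Let $\zeta:=2\widetilde\psi((v+v_*)/2)$. Since
$|\widetilde\psi+\widetilde\psi_*-\zeta\mathbf 1_{|z|\le1}|\le C\min\{|z|,1\}$,
Lemma \ref{lem:ratio} yields
\[
\Big|{\rm II}-\iint_{|z|\le1}F\ell\,\zeta z_1\Big|\le CB^{1/2}(D+G)^{1/2}.
\]
The remaining integral contains only one power of $z$, so a cancellation is needed.
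Let $Y:=\mathbf 1_{|z|\le1}|z|^2\Pi e_1$. This field is tangent to the spheres
$\{|z|={\rm const}\}$, and therefore, in the sense of distributions,
\[
\tn\cdot(\zeta Y)=-2(N-1)\zeta z_1\mathbf 1_{|z|\le1}.
\]
On the other hand, $\tn(F\ell)=F\ell\,\xi+(\nabla_v+\nabla_{v_*})F$, and
$\nabla_v+\nabla_{v_*}$ annihilates functions of $z$. Two integrations by parts give
\[
2(N-1)\iint_{|z|\le1}F\ell\,\zeta z_1
=\iint\zeta F\ell\,Y\cdot\Pi\xi-\iint F\,Y\cdot(\nabla_v+\nabla_{v_*})\zeta .
\]
The last term is bounded by $CG$. As $\varpi\ge1/2$ for $|z|\le1$, the first one is
bounded by
\[
CD^{1/2}\Big(\iint_{|z|\le1}F|z|^2\ell^2\Big)^{1/2}\le C(D+G).
\]

\noindent(ii) Write $f=\rho T^{-N/2}g(y)$ with $y=(v-u)/\sqrt T$. Then $g$ is a
probability density with mean zero and $\int|y|^2g\,dy=N$. For every $\alpha$,
\bq\label{J}
D=\nu\rho J,\qquad J:=\int\frac{|\nabla g|^2}g\,dy-N=\int\frac{|\nabla g+yg|^2}g\,dy .
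\eq
We have $b_1=u_1a_1+\rho\sqrt T\int y_1g\log g\,dy$ and $b_2=u_1a_2+\rho\kappa$.
The convective parts cancel, and
\bq\label{FPpair}
a_1b_2-a_2b_1=\rho\kappa\,a_1-a_2\,\rho\sqrt T\int y_1g\log g\,dy .
\eq
The second moment of $g$ bounds $\int g\log_-^2g\,dy$. By the Gagliardo--Nirenberg
inequality for $\sqrt g$,
\[
\int g\log_+^2g\,dy\le C\int g^{1+1/N}dy\le C(1+J)^{1/2}.
\]
Moreover, $\int y_1g\log g\,dy=\int(\pa_1g+y_1g)\log g\,dy$. We apply the
Cauchy--Schwarz inequality to each side of this identity and obtain
\[
\Big|\int y_1g\log g\,dy\Big|\le C\min\{1,J^{1/2}\}(1+J)^{1/4}\le CJ^{1/2}.
\]
Since $|a_2|\le\pi\rho$ and $\nu=\rho$, the last term in \eqref{FPpair} is bounded
by $C\rho^2\sqrt{TJ}\le C(G+D)$. Finally,
$a_1\ge\rho(\log\rho-\frac N2\log T-C)$ and $\kappa\le C\min\{T,\sqrt T\}$, so that
\[
\rho\kappa\,a_1\ge\rho^2\kappa\log_+\rho-C(E+G).
\]
The assertion now follows from \eqref{pair}.
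\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:equi}]
Boundedness follows from Lemma \ref{lem:M}. Let $\phi$ be supported in
$\{|v|\le R\}$. It is enough to bound $|\la Q_\delta(f),\phi\ra|$ by an
equi-integrable family plus one of arbitrarily small $L^1$ norm. We shall use that
$(hM)^{1/2}$ is equi-integrable whenever $h\ge0$ is.

\noindent$\bullet$ (Landau) Let $S_L:=\{|v|^2+|v_*|^2\le2L^2\}$, which is a set of
the type allowed in \eqref{iso}. On $S_L$, we have
$z_1^2\le C_Lz_1(\psi-\psi_*)$. Thus, for $K>1$,
\[
\iint_{S_L}Fz_1^2\le C_LK+\frac{C_L}{\log K}\iint z_1(\psi-\psi_*)F\log_+F .
\]
By Lemma \ref{lem:gain}, the left-hand side is equi-integrable. By \eqref{iso}, so
is $\iint_{S_L}F|z|^2$. Now $k_\phi$ vanishes unless $\min\{|v|,|v_*|\}\le R$. For
$r\le1$ and $L\ge R$, we therefore deduce from \eqref{near} that
\[
|\la Q_\delta(f),\phi\ra|\le C_\phi\Big(r^{1+\gamma/2}M+Z_{R,L}
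+r^\gamma\iint_{S_L}F|z|^2\Big).
\]
By Lemmas \ref{lem:M} and \ref{lem:mom}, the first two terms are small in
$L^1(\Omega)$ when $r$ is small and $L$ is large.

\noindent$\bullet$ (VFP) From
$\la Q_\delta(f),\phi\ra=-\nu\int(T\nabla f+(v-u)f)\cdot(\nabla\phi(v)-\nabla\phi(u))$
and \eqref{J}, we get $|\la Q_\delta(f),\phi\ra|\le C_\phi(TGD)^{1/2}$. We use this
where $T<r$, and \eqref{FPG} on $U:=\{T\ge r,\ W<L^2\}$, to obtain
\[
|\la Q_\delta(f),\phi\ra|\le C_\phi\big(r^{1/2}M+Z_{R,L}+L^2\nu\rho\,\mathbf 1_U\big).
\]
It remains to show that $\nu\rho\,\mathbf 1_U$ is equi-integrable. From here on,
constants may depend on $r$ and $L$. Let $c_1=v_1-u_1$. On $U$, the mean velocity is
bounded, so $\int\min\{c_1^2,1\}f\le C\rho\kappa$. Hence
\[
\rho=\int\frac{c_1^2}{1+c_1^2}f-\int\arctan(c_1)\,\pa_{v_1}f
\le C\rho\kappa+C\rho\,\kappa^{1/2}(1+J)^{1/2},
\]
which implies $1\le C\kappa(1+J)$. Since $\nu\rho(1+J)\le G/r+D$ on $U$, we find
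\[
\nu\rho\,\mathbf 1_U\le C(\nu\rho\kappa\,\mathbf 1_U)^{1/2}M^{1/2}.
\]
The function $\nu\rho\kappa\,\mathbf 1_U$ is bounded on $\{\rho\le K\}$. On
$\{\rho>K\}$, it is at most $K^{\alpha-1}B$ if $\alpha<1$, because
$\rho^2\kappa\le B$. If $\alpha=1$, it is at most $\rho^2\kappa\log_+\rho/\log K$
there. By \eqref{B} and Lemma \ref{lem:gain}, it is equi-integrable in both cases,
and the proof is complete.
\end{proof}

\section{Global existence of weak solutions}\label{sec:main}

We now prove Theorem \ref{thm}. Subsequences are chosen by a diagonal argument, so
that all the convergences below hold for every $t_*$.

\subsection{Strong compactness via velocity averaging}
By \eqref{basic} and the Dunford--Pettis theorem, $f_\delta\rightharpoonup f\ge0$
weakly in $L^1(\T\times\R^N\times(0,t_*))$ along a sequence $\delta\to0$. The energy
and entropy bounds pass to $f(t)$ for a.e. $t$.

As in \cite{Li94,Vi96}, we apply velocity averaging to a bounded function of
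$f_\delta$. Let $\beta(s)=s/(1+\e s)$, and write $A=A_{f_\delta}$, $b=b_{f_\delta}$,
and $\beta=\beta(f_\delta)$. Then \eqref{chain} reads
\bq\label{ren}
(\pa_t+v_1\pa_x)\beta=\nabla^2:(A\beta)+\nabla\cdot\big((b-\nabla\cdot A)\beta\big)
+(f_\delta\beta'-\beta)\nabla\cdot b-\delta E^2f_\delta\beta'
-\beta''A\nabla f_\delta\cdot\nabla f_\delta .
\eq
For fixed $\e$ and $R$, the functions $A\beta$, $(b-\nabla\cdot A)\beta$, and
$\nabla\cdot b$ are bounded in $L^1(\{|v|\le R\})$ uniformly in $\delta$. In the
Landau case this follows from the energy bound, since $|z|^\gamma$ is locally
integrable. In the VFP case it follows from Lemma \ref{lem:M} and
\[
\nu(T+|v-u|)\beta\le\nu(T+|v-u|^2)f_\delta+\nu/\e,\qquad\nabla\cdot b=N\nu .
\]
The absorption term is bounded in $L^1$ by \eqref{basic}. The last term in
\eqref{ren} is nonnegative, so testing with $\chi_R$ bounds it in
$L^1(\{|v|\le R\})$ as well. Thus Lemma \ref{lem:avg} applies to $\beta(f_\delta)$.

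By the entropy bound, $\|f_\delta-\beta(f_\delta)\|_{L^1}\to0$ as $\e\to0$,
uniformly in $\delta$. It follows that
\bq\label{avg}
\int f_\delta\vp\to\int f\vp\quad\mbox{in }L^1(\Omega)
\eq
for $\vp\in C_c^\infty(\R^N)$. Lemma \ref{lem:mom} extends \eqref{avg} to
$\vp=\jv^2$. We extract a subsequence along which \eqref{avg} holds a.e. for this
$\vp$ and for a countable dense family of test functions. Then, for a.e. $(x,t)$,
\bq\label{narrow}
\jv^2f_\delta(x,v,t)\,dv\to\jv^2f(x,v,t)\,dv\quad\mbox{narrowly on }\R^N .
\eq

\subsection{Passing to the limit $\delta\to0$}
Fix a point $(x,t)$ at which \eqref{narrow} holds, and let $\vp\in C^2(\R^N)$ have
bounded Hessian. We claim that
\bq\label{ae}
\la Q_\delta(f_\delta),\vp\ra\to\la Q(f),\vp\ra .
\eq
In the Landau case, the kernels $\varpi k_\vp$ are bounded by
$C|z|^{\gamma+2}\le C\jv^2\la v_*\ra^2$. Since $\gamma>-2$, they converge locally
uniformly to the continuous function $|z|^\gamma k_\vp$. The products of the
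measures in \eqref{narrow} converge narrowly, and \eqref{ae} follows. In the VFP
case, if $\rho_f(x,t)>0$, then the regularized frequency, the mean velocity, and the
temperature converge to $\rho_f^\alpha$, $u_f$, and $T_f$. If $\rho_f(x,t)=0$, then
$E_{f_\delta}\to0$, and \eqref{FPG} shows that the left-hand side of \eqref{ae}
tends to zero. This proves the claim.

By \eqref{ae}, Proposition \ref{prop:equi}, and Vitali's theorem,
\[
\la Q_\delta(f_\delta),\phi\ra\to\la Q(f),\phi\ra\quad\mbox{in }L^1(\Omega)
\]
for every test function $\phi$. In the weak form of \eqref{reg}, the artificial
diffusion is $O(\delta)$ and the absorption vanishes by \eqref{absorb}. Hence $f$
satisfies Definition \ref{def} (ii).

In particular, for $\phi\in C_c^2(\T\times\R^N)$, the function
$t\mapsto\iint f\phi\,dvdx$ is absolutely continuous, with initial value
$\iint f_0\phi\,dvdx$. In view of the energy and entropy bounds, $f$ has a
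representative which is weakly continuous in $L^1$ and satisfies $f(0)=f_0$.
Assertion (i) of the theorem follows from \eqref{ae}, Lemma \ref{lem:M}, and Fatou's
lemma, with $M_\infty:=C_N\liminf_{\delta\to0}M$.

\subsection{Proof of Theorem \ref{thm}: conservation laws and $H$-theorem}

\subsubsection{Conservation laws}
Let $\vp$ be one of $1$, $v_i$, and $|v|^2$. The Hessian of $\chi_R\vp$ is bounded
uniformly in $R\ge1$. Dominated convergence in \eqref{wL} or \eqref{wF} gives
$\la Q(f),\chi_R\vp\ra\to\la Q(f),\vp\ra=0$ a.e. as $R\to\infty$. By assertion (i),
this convergence holds in $L^1(\Omega)$. We let $R\to\infty$ in
\[
\iint\chi_R\vp\,(f(t)-f_0)\,dvdx=\int_0^t\!\!\int_\T\la Q(f),\chi_R\vp\ra\,dxds
\]
and obtain \eqref{cons}. For $\vp=1$ and $\vp=v_i$, the flux $v_1\vp f$ is
integrable. The same argument with an additional test function of $(x,t)$ thus
proves assertion (ii).

\subsubsection{Boltzmann's $H$-theorem}
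By \eqref{ent} and \eqref{absorb}, uniformly for $t\le t_*$,
\bq\label{Hd}
\iint f_\delta(t)\log f_\delta(t)\,dvdx+\int_0^t\!\!\int_\T D_\delta(f_\delta)\,dxds
\le\iint f_0\log f_0\,dvdx+o(1).
\eq
Wherever \eqref{narrow} holds, we have $D(f)\le\liminf D_\delta(f_\delta)$. In the
Landau case this follows from \eqref{dual}, because $\varpi\to|z|^\gamma$ in
$C^1_{loc}(\{z\ne0\})$. In the VFP case it follows from the lower semicontinuity of
the Fisher information if $\rho_f>0$, and it is trivial if $\rho_f=0$.

We average \eqref{Hd} over $t\in(t_0,t_0+h)$. We then let $\delta\to0$, using
Fatou's lemma and the weak lower semicontinuity of the entropy on sets of bounded
energy. Finally, we let $h\to0$, using the same semicontinuity and the weak
continuity of $f$. This proves \eqref{H} at every $t_0$. Together with \eqref{cons}
and \eqref{carl}, it also gives the uniform-in-time bound in Definition \ref{def}
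(i). The proof of Theorem \ref{thm} is complete. \qed

\appendix
\section{Proof of Lemma \ref{lem:ratio}}\label{app}

Let $\sigma:=\min\{1,2+\gamma\}>0$ and $\omega(z):=\min\{|z|^3,|z|^\sigma\}$. We
claim that
\bq\label{unit}
\iint_{|z|\ge1}F\ell^2\le C\mathcal I,\qquad
\mathcal I:=\iint\omega(z)F\big(1+|\Pi\xi|^2\big),
\eq
for every function $f(v)$ which is comparable to $\jv^{-q}$ and has finite Fisher
information. All constants in this appendix depend only on $N$ and $\gamma$.

The lemma follows from \eqref{unit} by scaling. Indeed, applying it to
$f(r\,\cdot)$ with $r\le1$ gives
\[
\iint_{|z|\ge r}F\ell^2\le C\iint\omega(z/r)F\big(1+|\Pi\xi|^2\big).
\]
We integrate this against $2r\,dr$ over $(0,1)$, and use \eqref{varpi} together with
\[
\int_0^1\omega(z/r)\,r\,dr\le2\min\{|z|^2,|z|^\sigma\}\le C|z|^2\la z\ra^\gamma .
\]

To prove \eqref{unit}, let $\mu(v):=\int\omega(z)f_*\,dv_*$, so that
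$\int f\mu\le\mathcal I$. By symmetry,
\[
\iint_{|z|\ge1}F\ell^2\le4\iint_{|z|\ge1}F\log_+^2\frac{\mu(v)}{f_*}
+4\iint_{|z|\ge1}F\log_+^2\frac f{\mu(v)}=:4\,{\rm I}+4\,{\rm II}.
\]

\noindent$\bullet$ Estimate of I: We have $s\log_+^2(y/s)\le y$ for $s,y>0$. For
$|z|\ge1$, the choice $y=\mu|z|^{-N-1}$ yields
\[
f_*\log_+^2(\mu/f_*)\le2(N+1)^2f_*\log^2|z|+2\mu|z|^{-N-1}.
\]
The integral of the right-hand side over $\{v_*:|z|\ge1\}$ is at most $C\mu(v)$.
Hence ${\rm I}\le C\mathcal I$.

\noindent$\bullet$ Estimate of II: We show that, for all sufficiently large $L$,
\bq\label{level}
\iint_{|z|\ge1,\ v\in\Sigma_L}F\le CL^{-\sigma}\mathcal I,\qquad
\Sigma_L:=\{v:f(v)>L^{5(N+4)}\mu(v)\}.
\eq
Since also $\iint_{|z|\ge1}F\le\mathcal I$, the layer cake formula then gives
${\rm II}\le C\mathcal I$.

The region $|z|>L$ contributes at most $L^{-\sigma}\mathcal I$ to \eqref{level}.
Let $0\le\eta(z)\le1$ be a smooth radial function which equals $1$ for
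$1\le|z|\le L$, is supported in $\frac12\le|z|\le2L$, and has first and second
derivatives bounded independently of $L$. Define
\[
m(v):=\int\eta f_*\,dv_*,\qquad\mathcal A(v):=\int\eta\,\Pi f_*\,dv_*,\qquad
h(v):=\int\eta\frac{|\Pi\nabla f_*|^2}{f_*}\,dv_* .
\]
Then $m\le C\mu$, and it remains to prove $\int_{\Sigma_L}fm\le C\mathcal I/L$.
Expanding $|\Pi\xi|^2$ and integrating the cross term by parts in $v$ and $v_*$, we
obtain
\bq\label{fisher}
\int\frac{\mathcal A\nabla f\cdot\nabla f}f=\int fh
=\frac12\iint\eta F|\Pi\xi|^2-\iint F\,\nabla_z^2:(\eta\Pi)\le C\mathcal I .
\eq
We split $\Sigma_L$ according to the ellipticity of $\mathcal A$, and set
$\Gamma:=\{v:\mathcal A(v)\ge L^{-4}\mu(v)I\}$.

If $v\notin\Gamma$, there is a unit vector $n$ with
$\mathcal An\cdot n\le L^{-4}\mu$. We integrate the identity
\[
\nabla_z\cdot\big(\eta\,(z\cdot n)\Pi n\big)=\eta\big(N|\Pi n|^2-(N-1)\big)
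\]
against $f_*\,dv_*$. The Cauchy--Schwarz inequality gives
\[
(N-1)m\le N\mathcal An\cdot n+2L(\mathcal An\cdot n)^{1/2}h^{1/2}
\le CL^{-1}(\mu+h).
\]
By \eqref{fisher}, we conclude that $\int_{\R^N\setminus\Gamma}fm\le C\mathcal I/L$.

Now let $v\in\Gamma\cap\Sigma_L$ and $s:=L^{-5}$. For $|y|\le s$, we have
\[
|\mathcal A(v+y)-\mathcal A(v)|\le Cs\int_{|z|\ge1/4}f_*\,dv_*\le Cs\mu(v).
\]
Thus, for large $L$,
\bq\label{ell}
\mathcal A(v+y)\ge\tfrac12L^{-4}\mu(v)I\qquad\mbox{for }|y|\le s .
\eq
Let $\lambda$ be the uniform probability measure on $\{s/2\le|y|\le s\}$. By the
definitions of $\mu$ and $\Sigma_L$, again for large $L$,
\[
\int f(v+y)\,d\lambda(y)\le Cs^{-N-3}\mu(v)\le Csf(v)\le\tfrac14f(v).
\]
It follows that, for a.e. such $v$,
\[
f(v)\le4\int\big|\sqrt{f(v)}-\sqrt{f(v+y)}\big|^2d\lambda(y)
\le s^2\int\!\!\int_0^1\frac{|\nabla f|^2}f(v+\tau y)\,d\tau\,d\lambda(y).
\]
We multiply by $\mu(v)$, use \eqref{ell} at $v+\tau y$, and integrate in $v$. With
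\eqref{fisher}, this gives
\[
\int_{\Gamma\cap\Sigma_L}f\mu\le2s^2L^4\int\frac{\mathcal A\nabla f\cdot\nabla f}f
\le CL^{-6}\mathcal I .
\]
Since $m\le C\mu$, we have proved \eqref{level}, and hence the lemma. \qed

\end{document}
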